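\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Higher rank lattices in groups of homeomorphisms of the spheres of dimension two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a torsion-free cocompact lattice in a product of two trees. We prove that $\Gamma$ acts faithfully on the two-dimensional sphere by bi-Lipschitz homeomorphisms. This applies to irreducible arithmetic lattices in any characteristic and to the simple groups of Burger and Mozes. Now let $\Gamma$ be a torsion-free cocompact lattice in $\PGL_3(K)$, where $K$ is a non-archimedean local field, or more generally an $\tilde A_2$-lattice. We prove that $\Gamma$ acts faithfully on the three-dimensional sphere by bi-Lipschitz homeomorphisms. These actions extend the action on a Cantor set at infinity and preserve no probability measure. Hence the rigidity which Zimmer's program predicts for non-archimedean lattices fails for homeomorphisms, already on a surface.
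\end{abstract}

\section{Actions of higher rank lattices on spheres}

A higher rank lattice is expected to have no action on a manifold of small dimension, apart from those which come from linear algebra. In dimension one, no differentiability is needed for this. By Deroin and Hurtado \cite{DH}, irreducible lattices in higher rank real semisimple Lie groups with finite centre have no nontrivial orientation-preserving action on the line. The same holds for $p$-adic groups (see \cite{WM}). In higher dimension, the rigidity theorems mostly concern diffeomorphisms: see Brown, Fisher and Hurtado \cite{BFH} for real Lie groups. Over a non-archimedean field, the prediction, which goes back to Zimmer, is that the actions are isometric. For recent results on differentiable actions in small dimension, see \cite{GC} and \cite{Gap}.

In this article, we show that this prediction is false for homeomorphisms, and even for bi-Lipschitz homeomorphisms, as soon as the dimension is two. All our trees are locally finite, with vertices of degree at least three. All our actions on spheres preserve the orientation.

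\begin{theorem}\label{thmtrees}
Let $T_1$ and $T_2$ be trees and let $\Gamma$ be a subgroup of $\mathrm{Aut}(T_1)\times\mathrm{Aut}(T_2)$ which acts freely and cocompactly on $T_1\times T_2$. Then $\Gamma$ has a faithful action on $\mathbb S^2$ by bi-Lipschitz homeomorphisms with the following properties.
\begin{enumerate}
\item There is an invariant Cantor set which is equivariantly homeomorphic to $\partial T_1$.
\item There is no invariant probability measure.
\end{enumerate}
\end{theorem}

This covers the torsion-free cocompact lattices in $\PGL_2(K)\times\PGL_2(K')$, for any non-archimedean local fields $K$ and $K'$. It also covers the finitely presented torsion-free simple groups of Burger and Mozes \cite{BM}.

The proof of Theorem \ref{thmtrees} is short and relies on a splitting of $\Gamma$. A lattice in a simple group of higher rank has property (T) and does not split. Our main theorem deals with such lattices, and we need some vocabulary to state it.

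An \emph{$\tilde A_2$-building} of order $q\geq2$ is a simply connected two-dimensional simplicial complex $X$, with vertices coloured by $\mathbb Z/3\mathbb Z$ so that adjacent vertices have different colours, in which each vertex link is the incidence graph of a projective plane of order $q$. With equilateral triangles, it is a CAT(0) space. We direct each edge from colour $i$ to colour $i+1$, so that the boundary of each triangle is a directed cycle. An edge $e'$ \emph{prolongs} an edge $e$ if $e'$ starts where $e$ ends and no triangle contains both. A \emph{ray} is an infinite sequence of edges, each of which prolongs the previous one. Rays are geodesic. Their endpoints form a Cantor set $\Omega(X)\subset\partial X$, the set of points of the projective plane at infinity.

\begin{definition}
An \emph{$\tilde A_2$-lattice} is a group which acts freely and cocompactly on an $\tilde A_2$-building by automorphisms preserving the directions of the edges.
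\end{definition}

\begin{theorem}\label{thmbuilding}
Let $\Gamma$ be an $\tilde A_2$-lattice with building $X$. Then $\Gamma$ has a faithful action on $\mathbb S^3$ by bi-Lipschitz homeomorphisms with the following properties.
\begin{enumerate}
\item There is an invariant Cantor set which is equivariantly homeomorphic to $\Omega(X)$.
\item There is no invariant probability measure.
\end{enumerate}
\end{theorem}

Taking for $X$ the Bruhat--Tits building, we obtain the following corollary.

\begin{corollary}\label{corPGL}
Let $K$ be a non-archimedean local field and let $\Gamma$ be a torsion-free cocompact lattice in $\PGL_3(K)$. There is an embedding of $\mathbb P^2(K)$ in $\mathbb S^3$ for which the projective action of $\Gamma$ extends to a faithful action on $\mathbb S^3$ by bi-Lipschitz homeomorphisms. This action is not topologically conjugate to an isometric action.
\end{corollary}

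\begin{remark}
For $K=\mathbb Q_p$, the classical action of such a lattice is an isometric action on $\mathbb{CP}^2$, which has dimension four. In positive characteristic there is no classical action in any dimension, as the complex linear representations have finite image \cite{Mar}. The lattices of exotic $\tilde A_2$-buildings have no infinite linear image over any field \cite{BCL}.
\end{remark}

\begin{remark}
The closest general construction that we know uses proper actions. By thickening a two-dimensional classifying space, one makes the above groups act properly on $\mathbb R^5$, hence on $\mathbb S^5$ with a fixed point (see \cite{BKK}). This method cannot reach our dimensions, since these groups have no proper action on a contractible manifold of dimension less than four \cite{BKK,Sch}. The boundary actions themselves are studied in \cite{NW}, as totally disconnected substitutes for actions on manifolds.
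\end{remark}

Our theorems do not contradict the conjectures on smooth actions, and they do not decide the case of lattices in real Lie groups. We are also unable to answer the following question.

\begin{question}
Does some $\tilde A_2$-lattice act faithfully by homeomorphisms on a compact surface?
\end{question}

\section{Distortion elements and groups acting on trees}

An element $g$ of a group is \emph{distorted} if, in some finitely generated subgroup which contains it, the word length of $g^n$ is $o(n)$. Polterovich \cite{Pol} and Franks and Handel \cite{FH} used distorted elements to rule out area-preserving actions of non-uniform lattices by diffeomorphisms of surfaces. Militon \cite{Mil1,Mil2} studied what remains of this obstruction for homeomorphisms. On a compact orientable surface with boundary, he proved that a homeomorphism isotopic to the identity is distorted exactly when its iterates spread a fundamental domain of the universal cover sublinearly. On the sphere, every homeomorphism is distorted, by Calegari and Freedman \cite{CF}.

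One could hope that some other argument forbids non-classical actions of lattices on the sphere. Theorem \ref{thmtrees} shows that there is none in general. Its topological part holds for a larger class of groups, which includes lattices with distorted elements.

\begin{theorem}\label{thmgeneral}
Let $\Gamma$ be a group which acts on a tree $T$ with finitely many orbits of vertices. Suppose that the vertex stabilizers are finitely generated free groups. Then $\Gamma$ has a faithful action on $\mathbb S^2$ by homeomorphisms, with an invariant Cantor set which is equivariantly homeomorphic to $\partial T$.
\end{theorem}

\begin{corollary}
Every torsion-free subgroup of finite index of $\mathrm{SL}_2(\mathbb Z[1/p])$ has a faithful action on $\mathbb S^2$ which extends its action on $\mathbb P^1(\mathbb Q_p)$.
\end{corollary}

\begin{proof}
The stabilizers of the vertices of the Bruhat--Tits tree are torsion-free and commensurable with $\mathrm{SL}_2(\mathbb Z)$. Hence they are free of finite rank.
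\end{proof}

We borrow two ideas. Replacing a tree by a union of spheres with holes, with parametrized boundary circles, is familiar from the theory of braided Thompson groups (see \cite{FK}). Coding the boundary of an $\tilde A_2$-building by a shift is due to Robertson and Steger \cite{RoS}. The new point in Theorem \ref{thmbuilding} is a family of homeomorphisms of $\mathbb S^3$ for which each defining relation of $\Gamma$ holds outside three balls. The balls are placed so that the errors can be corrected one after the other, at smaller and smaller scales.

Balls, discs and surfaces are piecewise linear (PL) and compact. We use the following standard facts (see \cite[Chapter 3]{RS}).
\begin{description}
\item[Fact 1.] Two orientation-preserving PL embeddings of a finite disjoint union of $n$-balls in the interior of a connected oriented $n$-manifold differ by a PL homeomorphism supported in the interior.
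\item[Fact 2.] A PL homeomorphism between the boundaries of two balls extends to the balls. The closure of the complement of a $3$-ball in a $3$-sphere is a ball. Hence a PL homeomorphism between two $3$-balls contained in $3$-spheres extends to the spheres.
\item[Fact 3.] Two $3$-balls which meet exactly along a disc of their boundaries form a ball. If a $3$-ball $V$ lies in a $3$-ball $D$ and meets $\partial D$ in a disc, then the closure of $D-V$ is a ball.
\end{description}

\section{Actions on spheres: case of a product of trees}

In this section, we prove Theorems \ref{thmgeneral} and \ref{thmtrees}.

\begin{proof}[Proof of Theorem \ref{thmgeneral}]
Let $V_0$ be a set of representatives of the orbits of vertices.

\textbf{First step: the stabilizers.} For $v\in V_0$, let $S_v$ be an oriented sphere with one hole for each edge $e$ at $v$. Choose PL parametrizations $\beta_{v,e}$ of the boundary circles by $\mathbb R/\mathbb Z$ which agree with the boundary orientation. Fix a disc in the interior of $S_v$ and a basis of the stabilizer $\Gamma_v$. By Fact 1, we can associate to each element $s$ of this basis an orientation-preserving PL homeomorphism of $S_v$ which is the identity on the disc and satisfies
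\begin{equation}\label{param}
s\circ\beta_{v,e}=\beta_{v,se}\quad\text{for every edge $e$ at $v$.}
\end{equation}
Modify these homeomorphisms inside the disc so that they induce there a basis of a free subgroup of the pure braid group on three strands. As $\Gamma_v$ is free, we obtain an action of $\Gamma_v$ on $S_v$. This action is faithful, and \eqref{param} holds for all $s\in\Gamma_v$.

\textbf{Second step: gluing.} The group $\Gamma$ acts on the disjoint union of the spaces $\Gamma\times_{\Gamma_v}S_v$, for $v\in V_0$. This union has one component $S_u$ for each vertex $u$ of $T$. By \eqref{param}, its boundary circles have well-defined parametrizations $\beta_{u,e}$ such that $\gamma\circ\beta_{u,e}=\beta_{\gamma u,\gamma e}$. For each edge $e$ with endpoints $u$ and $u'$, identify $\beta_{u,e}(t)$ with $\beta_{u',e}(-t)$. We obtain a surface $P$ with an action of $\Gamma$. An element which acts trivially preserves $S_v$, so it belongs to $\Gamma_v$ and is trivial.

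\textbf{Third step: embedding in the sphere.} Let $I=[0,1]^2$ and let $b$ be a counterclockwise parametrization of $\partial I$ with constant speed. Let $m$ be the maximal degree of $T$ and fix $0<\lambda<1/(2m)$. For $v\in V_0$ and each edge $e$ at $v$, Fact 1 provides a PL embedding $\varepsilon_{v,e}:S_v\to I$ such that $\varepsilon_{v,e}\beta_{v,e}=b$ and
$$\varepsilon_{v,e}\beta_{v,e'}(t)=\sigma_{v,e,e'}(b(-t))\quad\text{for }e'\neq e.$$
Here the $\sigma_{v,e,e'}$ are homotheties of ratio $\lambda$ which send $I$ to disjoint squares in $\Int I$.

We see $\mathbb S^2$ as two copies of $I$, where $b(t)$ in one copy is glued to $b(-t)$ in the other. Its length metric is bi-Lipschitz equivalent to the round one. Fix an edge $e_*$ of $T$. For a vertex $u$, let $|u|$ be its distance to $e_*$ and let $e(u)$ be the edge at $u$ which leads to $e_*$, with $e(u)=e_*$ if $|u|=0$. Choose $t_u\in\Gamma$ with $t_u^{-1}u\in V_0$. We embed $S_u$ by
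$$\sigma_u\circ\varepsilon_{t_u^{-1}u,\,t_u^{-1}e(u)}\circ t_u^{-1},$$
where $\sigma_u$ is defined by induction on $|u|$. For the two endpoints of $e_*$, the maps $\sigma_u$ are the inclusions of the two copies of $I$. If $u'$ is adjacent to $u$ and $|u'|=|u|+1$, then $\sigma_{u'}$ is the homothety of ratio $\lambda^{|u'|}$ onto the square bounded by the corresponding hole of $S_u$.

These embeddings fit together. They identify $P$ with $\mathbb S^2-\Lambda$, where $\Lambda$ is the Cantor set of points which belong to infinitely many squares $\sigma_u(I)$. We identify $\Lambda$ with $\partial T$. The square $\sigma_u(I)$ consists of the pieces and the ends which belong to the half-tree cut off by $e(u)$. As $\Gamma$ permutes the half-trees, its actions on $P$ and on $\partial T$ form an action on $\mathbb S^2$ by homeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtrees}]
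The stabilizer of a vertex of $T_1$ acts freely and cocompactly on $T_2$, so it is free of finite rank. We use the above construction with $T=T_1$ and a careful choice of the elements $t_u$.

Let $F\subset V_0\times T_2$ be a finite set which meets every orbit of vertices of $T_1\times T_2$. Fix a vertex $z$ of $T_2$ and choose $t_u$ so that $t_u^{-1}(u,z)\in F$. Fix $\gamma\in\Gamma$. The element $t_{\gamma u}^{-1}\gamma t_u$ sends a point of $F$ to a point at distance at most $d(z,\gamma z)$ from $F$. Hence it takes finitely many values as $u$ varies. Moreover $|\gamma u|-|u|$ is bounded. Up to homotheties whose ratios have bounded quotient, the restrictions of $\gamma$ to the pieces $S_u$ therefore form a finite set of PL maps. Thus $\gamma$ is locally $L$-Lipschitz on $P$ for some $L$.

As $m\lambda<1$, the set $\Lambda$ has zero one-dimensional Hausdorff measure. So any two points of $P$ are joined by paths in $P$ whose lengths are arbitrarily close to their distance. Hence $\gamma$ is $L$-Lipschitz on $\mathbb S^2$. The same argument applies to $\gamma^{-1}$.

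Suppose that $\mu$ is an invariant probability measure. Each piece $S_u$ has infinitely many translates and each point belongs to at most two pieces, so $\mu(P)=0$. For an oriented edge $e$ of $T_1$, let $a(e)$ be the measure of the set of ends towards which $e$ points. Then $a(e)$ is the sum of the $a(e')$ over the edges $e'$ which follow $e$ without backtracking, and each $e'$ follows at least two edges. Sum this identity over representatives of the finitely many orbits of pairs $(e,z')$, where $z'$ is a vertex of $T_2$. As $\Gamma$ acts freely on these pairs, we get $\sum a\geq2\sum a$. So $a=0$, although the two orientations of an edge have total weight one.
\end{proof}

\section{Actions on spheres: case of a building}

This section is devoted to the proof of Theorem \ref{thmbuilding}.

At a vertex $v$ of $X$, we call the edges which start at $v$ \emph{points} and the edges which end at $v$ \emph{lines}. A point and a line are \emph{incident} if they belong to a common triangle. This is the projective plane given by the link of $v$. Each edge has $q^2$ prolongations and prolongs $q^2$ edges. We write $(d,e,c)$ for a triangle whose edges follow each other in this cyclic order.

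\begin{definition}
A \emph{ladder} is a finite or infinite sequence of triangles $t_k=(e_{k+1},e_k,c_k)$, $k\geq0$, such that $t_k\neq t_{k+1}$ for every $k$.
\end{definition}

\begin{lemma}\label{ladder}
In a ladder, $c_{k+2}$ prolongs $c_k$. Conversely, let $(c_0,c_2,c_4,\ldots)$ be a ray and let $e_0$ be a line at its origin which is incident with $c_0$. Then these edges are part of an infinite ladder.
\end{lemma}

\begin{proof}
At the end of $c_k$, the lines $c_k$ and $e_{k+2}$ are distinct and both contain the point $e_{k+1}$. The point $c_{k+2}$ lies on $e_{k+2}$ and differs from $e_{k+1}$. Hence it does not lie on $c_k$.

For the converse, suppose that $e_{2j}$ is incident with $c_{2j}$. These two edges determine $t_{2j}$ and $e_{2j+1}$. At the end of $c_{2j}$, the point $e_{2j+1}$ lies on the line $c_{2j}$ and the point $c_{2j+2}$ does not. Let $e_{2j+2}$ be the line through these two points. This defines $t_{2j+1}$ and $t_{2j+2}$, and $t_{2j}\neq t_{2j+1}\neq t_{2j+2}$.
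\end{proof}

Let $\Sigma$ be the boundary of $[0,1]^4$ with its length metric. It is bi-Lipschitz equivalent to the round sphere $\mathbb S^3$. Fix a facet $\Pi$ of $\Sigma$. A family indexed by cells of $X$ is \emph{invariant} if it is constant on the orbits of $\Gamma$.

The two following propositions are the main steps of the proof. They are proved in Subsections \ref{subapprox} and \ref{subcorrect}.

\begin{proposition}\label{approx}
There exist $\lambda\in(0,1)$, invariant families of balls $A_e\subset\Pi$, $C_e\subset\Sigma$ and $B_{d,e}\subset\Sigma$, and an invariant family of orientation-preserving PL homeomorphisms $h_e$ of $\Sigma$ with the following properties. Here $e$ is any edge and $d$ is any line incident with the point $e$.
\begin{enumerate}
\item For any triangle $(d,e,c)$, the balls $A_e$, $B_{d,e}$ and $C_d$ are pairwise disjoint, and
$$h_e(A_e)=C_e,\qquad h_e(B_{d,e})=A_c,\qquad h_e(C_d)=B_{e,c}.$$
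Moreover, $h_dh_ch_e$ is the identity outside the interiors of $A_e$, $B_{d,e}$ and $C_d$.
\item If $(d,e,c)$ and $(d',e,c')$ are distinct triangles, then $A_{c'}\subset\Int B_{e,c}$. Equivalently, $B_{d',e}\subset\Int C_d$.
\item For any vertex $v$, the balls $A_e$, for $e$ starting at $v$, are pairwise disjoint. The balls $C_d$, for $d$ ending at $v$, cover $\Sigma$.
\item If $e'$ prolongs $e$, then $A_{e'}\subset\Int C_e$ and the restriction of $h_e^{-1}$ to $A_{e'}$ is a homothety of ratio $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{correct}
There exists an invariant family of bi-Lipschitz homeomorphisms $g_e$ of $\Sigma$ such that, for any triangle $(d,e,c)$, the following properties hold.
\begin{enumerate}
\item $g_e=h_e$ on $A_e$, $g_e(B_{d,e})=A_c$ and $g_e(C_d)=B_{e,c}$.
\item $g_dg_cg_e=\mathrm{Id}$.
\end{enumerate}
\end{proposition}

We first deduce the theorem from them.

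\begin{proof}[Proof of Theorem \ref{thmbuilding}]
For vertices $v$ and $w$, let $g_{w,v}$ be the product of the maps $g_e^{\pm1}$ along an edge path from $v$ to $w$. It does not depend on the path, because $X$ is simply connected. Moreover $g_{\gamma w,\gamma v}=g_{w,v}$. Fix a vertex $o$ and let $\gamma\in\Gamma$ act on $\Sigma$ by $g_{o,\gamma o}$. This is an action by orientation-preserving bi-Lipschitz homeomorphisms.

For an edge $e$ from $v$ to $w$, set
$$\hat A_e=g_{o,v}(A_e)=g_{o,w}(C_e).$$
Then $\gamma\hat A_e=\hat A_{\gamma e}$. If $e'$ prolongs $e$, then $\hat A_{e'}\subset\hat A_e$. If $(d,e,c)$ and $(d',e,c')$ are distinct triangles, then
$$\hat A_{c'}\subset g_{o,w}(B_{e,c})=g_{o,v}(C_d)=\hat A_d.$$
In particular, $\hat A_{c_{k+1}}\subset\hat A_{c_k}$ in any ladder.

\textbf{The Cantor set.} Let $\rho=(a_1,a_2,\ldots)$ be a ray with origin $v$. We have
$$\hat A_{a_n}=g_{o,v}\,h_{a_1}^{-1}\cdots h_{a_{n-1}}^{-1}(A_{a_n}).$$
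By item 4 of Proposition \ref{approx}, these nested balls shrink to a single point $x(\rho)$. By item 3, the map $x$ is injective on the set of rays with origin $v$. It is also continuous on this set.

We claim that, for any ray $\rho$ and any vertex $v$, some ray $\rho'$ with origin $v$ is asymptotic to $\rho$ and satisfies $x(\rho')=x(\rho)$. As every edge lies in a directed cycle, there is a directed path from $v$ to the origin of $\rho$. So it suffices to treat the case where this path is one edge $e_0$. If the first edge of $\rho$ prolongs $e_0$, add $e_0$ at the beginning of $\rho$. Otherwise, write $\rho=(c_0,c_2,\ldots)$ and take the ladder given by Lemma \ref{ladder}. Then $\rho'=(c_1,c_3,\ldots)$ is a ray with origin $v$ which stays at bounded distance from $\rho$. As the balls $\hat A_{c_k}$ are nested, $x(\rho')=x(\rho)$. This proves the claim.

Two asymptotic rays with the same origin coincide. Hence $x(\rho)=x(\rho')$ if and only if $\rho$ and $\rho'$ are asymptotic, and $x$ induces an equivariant embedding of $\Omega(X)$ in $\Sigma$.

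\textbf{Faithfulness.} Let $\gamma\neq1$, so that $\gamma o\neq o$. The directions at $o$ of the segments $[o,\gamma o]$ and $[o,\gamma^{-1}o]$ belong to two edges of the link. Each of these edges joins a point to a line. As $q\geq2$, some point $e$ lies on neither of these two lines. The edges of the link have length $\pi/3$, so $e$ makes an angle at least $2\pi/3$ with both directions. Let $\rho$ be a ray which begins with $e$. The angles between $[o,\gamma o]$ and the rays $\rho$ and $\gamma\rho$ have sum at least $4\pi/3$. For asymptotic rays in a complete CAT(0) space, this sum is at most $\pi$ \cite[Proposition II.9.3]{BH}. Hence $\gamma x(\rho)\neq x(\rho)$.

\textbf{Invariant measures.} Let $\mu$ be a finite invariant measure and set $a(e)=\mu(\hat A_e)$. Then $a(e)$ is at least the sum of the $a(e')$ over the prolongations $e'$ of $e$. Sum over representatives of the finitely many orbits of edges. As $\Gamma$ acts freely and each edge prolongs $q^2$ edges, $\sum a\geq q^2\sum a$. So $a=0$. The balls $\hat A_d=C_d$, for $d$ ending at $o$, cover $\Sigma$. Hence $\mu=0$.
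\end{proof}

\subsection{An action outside three balls}\label{subapprox}

\begin{proof}[Proof of Proposition \ref{approx}]
We build a model for each triangle, then for each edge, then for each vertex. As $\Gamma$ acts freely, we can make the choices on representatives of the orbits and transport them. All the maps below are PL and preserve the orientation.

\textbf{First step: triangles.} To a triangle $t=(d,e,c)$ we associate a $3$-sphere $\Sigma_t$ which contains three disjoint balls $W^d,W^e,W^c$ and three disjoint $1$-handles $J^d,J^e,J^c$ attached to them. The handle $J^e$ joins $W^d$ to $W^e$, the handle $J^c$ joins $W^e$ to $W^c$, and the handle $J^d$ joins $W^c$ to $W^d$. Let $R^e$ be the closure of the complement of $W^d\cup J^e\cup W^e$. It is a ball. We define $R^c$ and $R^d$ by cyclic permutation.

\textbf{Second step: edges.} To an edge $e$ we associate a $3$-sphere $\Sigma_e$ with a ball $W_e$. Let $U_e$ be the union of $W_e$ with an exterior collar $\partial W_e\times[0,2]$. For the triangles $t$ which contain $e$, choose pairwise disjoint discs $\delta_t\subset\partial W_e$. Choose pairwise disjoint balls $F_t$ such that $F_t\cap U_e$ is the disc $\Delta_t=\delta_t\times\{2\}$. Set
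$$J_t=(\partial W_e-\Int\delta_t)\times[0,1],\qquad R_{t,e}=(\delta_t\times[0,2])\cup F_t,$$
$$N_t=W_e\cup J_t\cup R_{t,e},\qquad V_t=N_t\cap U_e.$$
The balls $R_{t,e}$ are pairwise disjoint as $t$ varies. The ball $N_t$ is the union of the balls $V_t$ and $F_t$ along $\Delta_t$, and $V_t\cap\partial U_e=\Delta_t$. From now on, the symbols $\Delta_t,F_t,N_t,V_t$ refer to the edge $e$ of $t=(d,e,c)$.

We claim that there is a homeomorphism $\psi_{t,e}:\Sigma_t\to\Sigma_e$ such that
\begin{equation}\label{psi}
\begin{gathered}
\psi_{t,e}(W^e)=W_e,\qquad \psi_{t,e}(J^e)=J_t,\qquad \psi_{t,e}(R^e)=R_{t,e},\\
\psi_{t,e}(W^c\cup J^d)\subset F_t-U_e.
\end{gathered}
\end{equation}
First send $W^e$ to $W_e$ so that the attaching disc of $J^e$ goes to $\partial W_e-\Int\delta_t$. Extend this map to $J^e\to J_t$ by the product structures. It is now defined on the disc $\Theta=R^e\cap(W^e\cup J^e)$ of $\partial R^e$, and it sends $\Theta$ to a disc $\Theta'$ of $\partial R_{t,e}$. Extend it to $R^e\to R_{t,e}$. The ball $R_{t,e}$ is a cone over $\Theta'$ with apex in $\partial F_t-U_e$. The image of $W^c\cup J^d$ is a compact subset of this cone which misses $\Theta'$. Compose with a homeomorphism of the cone which fixes $\Theta'$ and pushes this subset close to the apex. Finally, extend the map over $W^d$ by Fact 2. This proves the claim.

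Now we compare two consecutive edges $d$ and $e$ of $t$. Set
$$\theta_t=\psi_{t,e}\psi_{t,d}^{-1}:\Sigma_d\to\Sigma_e,\qquad E_d=\Sigma_d-\Int W_d,\qquad \tau_t=\theta_t^{-1}(V_t).$$
Then $\theta_t(E_d)=N_t$, so $\tau_t$ is a ball in $E_d$ which meets $\partial E_d$ in a disc. By \eqref{psi}, the set $\psi_{t,e}^{-1}(V_t)$ misses $W^c\cup J^d$ and $\Int W^d$. It is therefore contained in $R^d$, and $\tau_t\subset R_{t,d}$. Consequently, \emph{the balls $\tau_t$, for the triangles $t$ which contain $d$, are pairwise disjoint.}

\textbf{Third step: vertices.} Fix a vertex $v$. Embed its link in the interior of $\Pi$ and thicken it. We obtain pairwise disjoint balls $O_e$, one for each point $e$, and pairwise disjoint balls $Z_d$, one for each line $d$. The intersection $O_e\cap Z_d$ is a disc of both boundaries if $e$ and $d$ are incident, and is empty otherwise. By Facts 1 and 2, there are homeomorphisms $\iota_e:U_e\to O_e$ such that $\iota_e(\Delta_t)=O_e\cap Z_d$ for each triangle $t=(d,e,c)$.

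Fix a line $d$. By Fact 3, the set
$$D_d=Z_d\cup\bigcup_{t=(d,e,c)}\iota_e(V_t)$$
is a ball, and so is the closure $Z'$ of $E_d-\bigcup_t\tau_t$. The homeomorphisms $\iota_e\theta_t:\tau_t\to\iota_e(V_t)$ send disjoint discs of $\partial Z'$ to disjoint discs of $\partial Z_d$, and they all respect the boundary orientations. By Facts 1 and 2, they extend to a homeomorphism $E_d\to D_d$, and then to a homeomorphism $\varphi_d^+:\Sigma_d\to\Sigma$.

Now fix a point $e$. On the ball $U_e\cup\bigcup_tF_t$, define
$$\varphi_e^-=\iota_e\ \text{ on }U_e,\qquad \varphi_e^-=\varphi_d^+\theta_t^{-1}\ \text{ on }F_t,\quad t=(d,e,c).$$
The two formulas agree on $\Delta_t$. The image of $F_t$ lies in the union of $Z_d$ and of the balls $O_{e'}$, where $e'\neq e$ is a point of the line $d$. It meets $O_e$ only in $\iota_e(\Delta_t)$. Two distinct lines through $e$ have no other common point, so the images of the balls $F_t$ are pairwise disjoint. Hence $\varphi_e^-$ is an embedding, and it extends to a homeomorphism $\varphi_e^-:\Sigma_e\to\Sigma$.

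By construction, $\varphi_e^-\theta_t=\varphi_d^+$ on $E_d$. In other words, for every triangle $t=(d,e,c)$,
\begin{equation}\label{corner}
\varphi_e^-\psi_{t,e}=\varphi_d^+\psi_{t,d}\quad\text{on }\Sigma_t-\Int W^d.
\end{equation}

\textbf{Fourth step: conclusion.} Each edge $e$ has received a map $\varphi_e^-$ from its origin and a map $\varphi_e^+$ from its end. For $t=(d,e,c)$, set
$$h_e=\varphi_e^+(\varphi_e^-)^{-1},\quad A_e=\varphi_e^-(W_e),\quad C_e=\varphi_e^+(W_e),\quad B_{d,e}=\varphi_e^-\psi_{t,e}(W^c).$$
By \eqref{corner} at the two endpoints of $e$, the map $\varphi_e^-\psi_{t,e}$ sends $(W^e,W^c,W^d)$ to $(A_e,B_{d,e},C_d)$, and the map $\varphi_e^+\psi_{t,e}$ sends it to $(C_e,A_c,B_{e,c})$. Outside the interiors of $W^d$, $W^e$ and $W^c$, the identity \eqref{corner} holds at the three vertices of $t$. This proves item 1.

For distinct triangles $t=(d,e,c)$ and $t'=(d',e,c')$, the ball $\psi_{t',e}(W^{c'})$ lies in $F_{t'}-U_e$. It misses $N_t$, so it lies in the interior of $\psi_{t,e}(W^d)$. This proves item 2.

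At a vertex, we have $A_e\subset O_e$ and $C_d=\Sigma-\Int D_d$. The ball $D_d$ misses $O_e$ when $d$ and $e$ are not incident, and it misses the other balls $Z_{d'}$. Hence the balls $D_d$ have no common point, which proves item 3. It also proves the inclusion in item 4.

The balls $h_e^{-1}(A_{e'})$, for $e'$ prolonging $e$, are thus pairwise disjoint in $\Int A_e$. Take $\lambda$ small enough for each of the finitely many orbits of edges. By Fact 1, we can modify $h_e$ in $\Int A_e$ so that $h_e^{-1}$ is a homothety of ratio $\lambda$ on each $A_{e'}$. This does not affect the other items.
\end{proof}

\begin{remark}
The third step is the place where the third dimension is needed: the incidence graph of a projective plane is not planar.
\end{remark}

\subsection{Correction of the relations}\label{subcorrect}

\begin{proof}[Proof of Proposition \ref{correct}]
By items 1 and 2 of Proposition \ref{approx}, for a given edge $e$, the ball $A_e$ and the balls $B_{d,e}$ are pairwise disjoint. Let $\mathcal H$ be the set of invariant families $g=(g_e)$ of homeomorphisms of $\Sigma$ such that $g_e=h_e$ outside $\bigcup_d\Int B_{d,e}$. For such a family and any triangle $(d,e,c)$, item 2 gives $g_e(B_{d,e})=A_c$ and $g_e(C_d)=B_{e,c}$. It also shows that $g_e=h_e$ on $\partial C_d$. So every element of $\mathcal H$ satisfies the first required property.

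\textbf{First step: a fixed point equation.} For $g\in\mathcal H$, define
$$(\Phi g)_e=\begin{cases}h_c^{-1}g_d^{-1}&\text{on }B_{d,e},\text{ for each triangle }(d,e,c),\\ h_e&\text{elsewhere.}\end{cases}$$
The map $g_d^{-1}$ sends $B_{d,e}$ onto $C_c$, and $h_c^{-1}$ sends $C_c$ onto $A_c$. On $\partial B_{d,e}$ we have $h_c^{-1}g_d^{-1}=h_c^{-1}h_d^{-1}=h_e$. Hence $\Phi g\in\mathcal H$.

Suppose that $\Phi g=g$ and fix a triangle $(d,e,c)$. Outside the interiors of $A_e$, $B_{d,e}$ and $C_d$, we have $g_dg_cg_e=h_dh_ch_e=\mathrm{Id}$. On $B_{d,e}$, we have $g_dg_cg_e=\mathrm{Id}$ by the definition of $\Phi$, since $g_c=h_c$ on $A_c$. For the same reason, $g_eg_dg_c$ is the identity on $B_{e,c}=g_e(C_d)$ and $g_cg_eg_d$ is the identity on $B_{c,d}=g_cg_e(A_e)$. So $g_dg_cg_e$ is also the identity on $C_d$ and on $A_e$. It therefore suffices to find a bi-Lipschitz fixed point of $\Phi$.

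\textbf{Second step: a formula for the iterates.} Let $g^0=h$ and $g^n=\Phi g^{n-1}$. These are families of PL homeomorphisms. Set $u_e^n=(g_e^n)^{-1}$. For $n\geq1$ and any triangle $(d,e,c)$,
\begin{equation}\label{rec}
u_e^n=g_d^{n-1}h_c\ \text{ on }A_c,\qquad g_e^n=h_c^{-1}u_d^{n-1}\ \text{ on }B_{d,e}.
\end{equation}
Outside the union of these balls $A_c$ we have $u_e^n=h_e^{-1}$, and outside the union of these balls $B_{d,e}$ we have $g_e^n=h_e$.

Fix an edge $e_0$ and a point $y_0\in\Sigma$. We compute $u_{e_0}^n(y_0)$ by applying the two rules \eqref{rec} alternately. Starting from $(e_{2j},y_j)$, one \emph{round} goes as follows.
\begin{enumerate}
\item If $y_j\in A_{c_{2j}}$ for some triangle $t_{2j}=(e_{2j+1},e_{2j},c_{2j})$, apply the first rule and set $y_{j+1}=h_{c_{2j}}(y_j)$. This point belongs to $C_{c_{2j}}$.
\item If $y_{j+1}\in B_{e_{2j+2},e_{2j+1}}$ for some triangle $t_{2j+1}=(e_{2j+2},e_{2j+1},c_{2j+1})$, apply the second rule.
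\end{enumerate}
We stop when the required triangle does not exist, or when the upper index has reached zero. The triangles depend only on $(e_0,y_0)$, and $n$ only limits their number.

These triangles form a ladder. Indeed, $t_{2j+1}\neq t_{2j}$ because $y_{j+1}$ belongs to $C_{c_{2j}}$, which misses $B_{c_{2j},e_{2j+1}}$. Likewise, $t_{2j+2}\neq t_{2j+1}$ because $y_{j+1}$ belongs to $B_{e_{2j+2},e_{2j+1}}$, which misses $A_{e_{2j+1}}$.

If we stop after $m$ complete rounds, then
\begin{equation}\label{formula}
u_{e_0}^n(y_0)=h_{c_1}^{-1}h_{c_3}^{-1}\cdots h_{c_{2m-1}}^{-1}\ \kappa\ h_{c_{2m-2}}\cdots h_{c_2}h_{c_0}(y_0),
\end{equation}
where $\kappa$ is either $h_{e_{2m}}^{-1}$ or $h_{e_{2m+1}}h_{c_{2m}}$.

\textbf{Third step: Lipschitz bounds.} There are finitely many maps $h_e$, so they are all $L$-bi-Lipschitz for some $L\geq1$. By Lemma \ref{ladder}, the edge $c_{k+2}$ prolongs $c_k$.

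Suppose that $m\geq1$. For $1\leq j\leq m-1$, the factor $h_{c_{2j-2}}$ in \eqref{formula} takes its value $y_j$ in $A_{c_{2j}}$. By item 4 of Proposition \ref{approx}, it acts there as a homothety of ratio $1/\lambda$. On the other side, each factor $h_{c_{2j-1}}^{-1}$ takes its value in $A_{c_{2j-1}}$, by the second rule. So each of the $m-1$ factors $h_{c_1}^{-1},\ldots,h_{c_{2m-3}}^{-1}$ acts as a homothety of ratio $\lambda$. These ratios cancel, and at most four other factors remain. If $m=0$, there are at most two factors.

For $y_0$ outside a two-dimensional polyhedron, the same formula \eqref{formula} holds near $y_0$ and all its factors are locally affine. Hence the derivative of $u_{e_0}^n$ and its inverse have norm at most $L^4$ there. As $u_{e_0}^n$ is a PL homeomorphism and $\Sigma$ carries a length metric, $u_{e_0}^n$ is $L^4$-bi-Lipschitz.

\textbf{Fourth step: convergence.} Let $m\geq1$ and $n,n'\geq2m$. If the computation stops before completing $m$ rounds, then $u_{e_0}^n(y_0)=u_{e_0}^{n'}(y_0)$. Otherwise both points belong to
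$$h_{c_1}^{-1}\cdots h_{c_{2m-3}}^{-1}(A_{c_{2m-1}}),$$
whose diameter is at most $\sqrt3\,\lambda^{m-1}$. Thus $(u_{e_0}^n)_n$ converges uniformly. Its limit is an $L^4$-bi-Lipschitz homeomorphism, and the inverses $g_{e_0}^n$ converge uniformly too. The limit family $g$ belongs to $\mathcal H$ and satisfies $\Phi g=g$.
\end{proof}

\end{document}
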